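\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{parskip,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\SQ}{\mathrm{SQ}}
\newcommand{\base}{\mathrm{base}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\congest}{\textsf{CONGEST}}

\title{Deterministic Almost-Optimal Routing in Unknown Networks\\ and Distributed Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
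We give a deterministic distributed algorithm that routes any set of point-to-point requests, in any network, almost as fast as the best offline schedule. If the requests admit paths of congestion and dilation $\OPT$, the algorithm connects all of them within $\OPT\cdot n^{o(1)}$ \congest{} rounds. The nodes know neither the topology nor $\OPT$, and the bound does not depend on the diameter. Earlier deterministic guarantees of this kind required the network to be an expander or its topology to be known in advance.

The algorithm carries the bit-by-bit separation of terminals, a technique from deterministic low-diameter clustering, over to a setting with congestion. Two consequences are:

-- A deterministic construction of low-congestion shortcuts whose quality is within a polylogarithmic factor of the shortcut quality $\SQ(G)$. It takes $O(\SQ(G)\cdot n^{\eps})$ rounds for any constant $\eps>0$.

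-- Deterministic algorithms for part-wise aggregation and minimum spanning tree in $\SQ(G)\cdot n^{o(1)}$ rounds. For minimum spanning tree this is optimal on every network, up to the factor $n^{o(1)}$.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

We study how fast a network can deliver messages when it may use neither random bits nor a map of itself. Our answer is that the two restrictions together cost only a factor of $n^{o(1)}$, on every network and for every pattern of traffic.

An instance of the problem is a set of \emph{requests}. A request has two ends, located at two nodes, and the ends know only a label that they share. The goal is to let the two ends of every request exchange a message. Let $\OPT$ be the least $q$ such that the requests can be joined by paths of length at most $q$ with at most $q$ paths through any edge. Every schedule that forwards the messages along edges needs $\Omega(\OPT)$ rounds, and Leighton, Maggs and Rao \cite{LMR94} proved that a central planner can achieve $O(\OPT)$. A distributed algorithm has to find the paths and a schedule for them, and the time it spends searching counts towards its running time.

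\subsection{Main Results}

Throughout the paper, $\rho(n)$ stands for a factor of the form $2^{O(\log^{2/3}n\,(\log\log n)^{1/3})}=n^{o(1)}$.

\begin{theorem}[Deterministic Routing]\label{thm:routing}
There is a deterministic \congest{} algorithm that, in every $n$-node network and for every set of requests, connects all requests by round $\OPT\cdot\rho(n)$.

For every constant $\eps>0$, there is also a deterministic algorithm that connects all requests by round $O(\OPT\cdot n^{\eps})$, using walks of congestion and dilation $\OPT\cdot\log^{O(1/\eps^2)}n$.
\end{theorem}

Neither algorithm needs to know $\OPT$. The two ends of a request learn when it has been connected.

\paragraph{Low-Congestion Shortcuts}
Many distributed algorithms repeatedly compute a sum or a minimum in every connected component of some subgraph. This task is called \emph{part-wise aggregation}. Ghaffari and Haeupler \cite{GH16} introduced low-congestion shortcuts to solve it. The relevant parameter of the network is its shortcut quality $\SQ(G)$, defined in Section~\ref{sec:prelim}. It lies between the diameter $D$ and $O(D+\sqrt n)$.

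\begin{theorem}[Deterministic Aggregation and Shortcuts]\label{thm:shortcuts}
Let a subgraph $G'$ of the network $G$ be given, with each node knowing its incident edges in $G'$.
\begin{enumerate}
\item Sums and minima of $O(\log n)$-bit values over all components of $G'$ can be computed deterministically in $\SQ(G)\cdot\rho(n)$ rounds.
\item For every constant $\eps>0$, a shortcut of quality $\SQ(G)\cdot\log^{O(1/\eps^2)}n$ for these components can be computed deterministically in $O(\SQ(G)\cdot n^\eps)$ rounds.
\end{enumerate}
\end{theorem}

\paragraph{Minimum Spanning Trees}
Garay, Kutten and Peleg \cite{GKP98} asked for \emph{universally optimal} algorithms, which are as fast as possible on each individual network. Haeupler, Wajc and Zuzic \cite{HWZ21} proved that computing a minimum spanning tree takes $\SQ(G)/\poly\log n$ rounds on every network $G$, even for an algorithm designed for $G$. We almost match their bound deterministically.

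\begin{corollary}\label{cor:mst}
A minimum spanning tree can be computed deterministically in $\SQ(G)\cdot\rho(n)$ \congest{} rounds.
\end{corollary}

\paragraph{Other Applications and Limits}
The universal-optimality statements for deterministic approximate shortest paths in \cite{RGHZL22} are conditional on a deterministic aggregation algorithm. Theorem~\ref{thm:shortcuts} provides one for all networks, up to the factor $\rho(n)$. We do not restate those reductions here.

We do not obtain a polylogarithmic overhead in the running time. To our knowledge, that is open even for randomized routing on expanders. We also make no attempt to minimize the number of messages.

\subsection{Previous Work and Barriers}

\paragraph{Routing and Universal Optimality}
On a graph of conductance $\phi$, routing takes $\poly(1/\phi)\cdot n^{o(1)}$ rounds if each node $v$ holds at most $\deg(v)$ request ends. This was first shown with randomization \cite{GKS17,GL18}. Chang and Saranurak \cite{CS20} gave a deterministic algorithm whose overhead has the same form as our $\rho(n)$, and Chang, Huang and Su \cite{CHS24} improved it.

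For general networks, two results are closest to ours. Haeupler, Patel, Roeyskoe, Stein and Zuzic \cite{HPRSZ24} showed that every network has deterministic forwarding tables that are competitive up to a polylogarithmic factor. These tables depend on the whole network, so the result applies when the topology is known. Haeupler, R\"acke and Ghaffari \cite{HRG22} handle unknown topologies by means of hop-constrained expander decompositions. Their algorithm is randomized, and its running time is $n^{o(1)}$ times a polynomial in the optimum.

For deterministic minimum spanning tree and aggregation in unknown networks, the general bound was $\tO(D+\sqrt n)$ \cite{KP98,HHW18}, where $\tO$ hides polylogarithmic factors. Better bounds were known for special classes. These include expanders \cite{CS20,CHS24} and graphs with good tree-restricted shortcuts, such as minor-free graphs \cite{HHW18,GH21}.

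\paragraph{Length-Constrained Flows and Emulators}
Haeupler, Hershkowitz and Saranurak \cite{HHS23} compute single-commodity flows along paths of length $h$ deterministically in $\poly(h)\cdot n^{o(1)}$ rounds. In our problem $h$ can be as large as $\OPT$, so a polynomial dependence on $h$ is too slow.

Sequential and parallel algorithms avoid this dependence with \emph{low-step emulators}. These are auxiliary graphs, built from expander hierarchies, in which long flow paths can be replaced by paths of few edges \cite{HHLRS24,HLSW25,HJLSW25}. As with hopsets \cite{Coh00}, an emulator for one length is used to build the emulator for the next. We follow this plan.

Two obstacles arise in a deterministic distributed implementation. First, an emulator edge of tiny capacity still costs a whole message whenever it is simulated, and we cannot thin out such edges by sampling. Second, without random delays, the obvious way to send messages along paths takes congestion \emph{times} dilation rounds.

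\subsection{Our Techniques and Contributions}

\paragraph{Separating Terminals Bit by Bit}
Our starting point is the clustering algorithm of Rozho\v{n} \textcircled{r} Elkin \textcircled{r} Grunau \textcircled{r} Haeupler \cite{REGH22}, which builds on \cite{RG20}. To separate many terminals from each other, it colors them red and blue according to one bit of their identifiers and solves only the resulting two-color problem. It does this once for each bit, and the costs add up.

The same reduction is useful for flows, because two colors make a single commodity. We group the terminals into clusters and color them by one bit of the \emph{cluster} identifier. We then pack short paths from red to blue. If few paths fit for every bit, a small total increase in edge lengths moves all clusters far apart. If many paths fit for some bit, we use them to improve the clustering, as in a cut-matching game \cite{KRV09,KKOV07}. The outcome is a set of far-apart clusters, each of which carries an embedded expander.

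This procedure needs global sums. As in \cite{REGH22}, we make them cheap by running it inside the clusters of a network decomposition.

\paragraph{Main Contribution: A General Scaling Result}
Given a graph $H$ and an integer $k$, we construct a graph $H'$ that embeds into $H$ with congestion and dilation about $k$. For every set of requests, passing from $H$ to $H'$ divides \emph{both} the congestion and the dilation by about $k$.

Scaling the two quantities together removes both obstacles. Since $H'$ may use every edge about $k$ times, an edge that we would like to sample with probability $i/k$ can instead receive exactly $i$ terminals. Since each scaling step involves only short paths, we can simulate the whole sequence of graphs with a fixed time-division schedule. After a few steps the optimum has dropped to $n^{o(1)}$, and a polynomial dependence on it is harmless.

\subsection{Roadmap}

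Section~\ref{sec:prelim} fixes notation and states the results that we import. Section~\ref{sec:packing} solves the two-color problem, and Section~\ref{sec:separation} uses it to separate terminals. The scaling result is in Section~\ref{sec:scaling}. Section~\ref{sec:routing} derives Theorem~\ref{thm:routing}, Theorem~\ref{thm:shortcuts} and Corollary~\ref{cor:mst}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Basic Notation}
Graphs are undirected and may have parallel edges, unless we say otherwise. Each edge gives two opposite \emph{arcs}, and an arc leads from its \emph{tail} to its \emph{head}. A \emph{path} is a walk without repeated vertices. The graph $kH$ has $k$ parallel copies of each edge of $H$. The conductance of a graph is the minimum, over nontrivial cuts, of the number of cut edges divided by the smaller of the degree sums of the two sides.

A \emph{terminal} is an additional vertex $a$ of degree one, attached to an ordinary vertex $\base(a)$. Its edge and the two arcs of that edge are called \emph{pendant}. For an ordinary vertex $v$ we set $\base(v)=v$.

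\paragraph{Routings and Shortcuts}
Requests have distinct $O(\log n)$-bit labels, so their number and $\OPT$ are polynomially bounded. A request with both ends at one node needs no communication, and we ignore it.

A \emph{routing} gives each request a walk between its ends. Its \emph{dilation} is the largest length of a walk, its \emph{congestion} is the largest number of traversals of an edge, and its \emph{quality} is the larger of the two. A \emph{fractional routing} gives each request a probability distribution over walks. Its dilation is taken over the supports, and its congestion counts expected traversals. Erasing loops turns walks into paths and increases neither quantity.

Let $P_1,P_2,\dots$ be disjoint vertex sets that induce connected subgraphs of $G$. A \emph{shortcut of quality $q$} for them consists of subgraphs $F_1,F_2,\dots$ such that any two vertices of $P_i$ are within distance $q$ in $G[P_i]\cup F_i$, and each edge lies in at most $q$ of the $F_i$. The number $\SQ(G)$ is the least $q$ for which every such family of sets has a shortcut of quality $q$. The single set $V(G)$ shows that $D\le\SQ(G)$.

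\paragraph{Parameters}
We assume that $n$ is large. We fix $N=n^{O(1)}$ bounding the size of every graph, and every length parameter, passed to the theorems of Sections~\ref{sec:packing}--\ref{sec:scaling}. Section~\ref{sec:onepass} checks that such an $N$ exists. The parameter $\gamma$ is either a constant in $(0,1)$ or $\gamma^*=(\log\log n/\log n)^{1/3}$. We set
\[
\Lambda=\lfloor\log_2N\rfloor+1,\qquad \lambda=(\log N)^{1/\gamma}.
\]
For both choices of $\gamma$,
\begin{equation}\label{eq:params}
\lambda^{O(1/\gamma)}\le n^{O(\gamma)}\qquad\text{and}\qquad\lambda^{O(1/\gamma)}=n^{o(1)}.
\end{equation}
Moreover, $n^{O(\gamma^*)}=\rho(n)$.

\subsection{Computational Models}

\paragraph{\congest{} Model}
The network is a connected graph $G$ on $n$ nodes. The nodes have unique $O(\log n)$-bit identifiers and share a polynomial upper bound on $n$. Time proceeds in synchronous rounds, and in one round each arc carries $O(\log n)$ bits. Local computation is free.

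An algorithm \emph{connects} a set of requests if it sets up a schedule that forwards a message in each direction between the ends of each request. The nodes record the schedule, so they can replay it later with new messages.

\paragraph{Virtual Graphs and Steps}
We often run algorithms on a virtual graph whose vertices are hosted by vertices of a graph $H$ and whose edges are \emph{realized} by walks in $H$. If these walks have congestion $c$ and dilation $d$, one round on the virtual graph takes $O(cd)$ rounds on $H$: we spend $O(c)$ rounds on each hop. Virtual vertices and edges are named by a host identifier and a counter.

A \emph{step} on $H$ consists of one \congest{} round on $H$ and one global sum. In the global sum each vertex contributes an $O(\log n)$-bit number, and all vertices learn the total.

\subsection{Known Tools}

On a graph of maximum degree $d$, a maximal independent set can be found deterministically in $\poly(d,\log N)$ rounds \cite{Lin92}. Applied to the line graph, this also gives a maximal matching. We use three further results.

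\begin{theorem}[{Expander Decomposition, \cite[Theorem 1.1 and the tradeoff following it]{CS20}}]\label{thm:CS}
Let $0<\eta<1$ and $\sqrt{\log\log N/\log N}\le\gamma<1$. On a simple graph with $N$ vertices, a deterministic algorithm with $\eta^{-O(1)}N^{O(\gamma)}$ rounds removes at most an $\eta$ fraction of the edges so that every remaining component with at least two vertices has conductance at least $\eta^{O(1)}\log^{-O(1/\gamma)}N$.
\end{theorem}

We apply this theorem to smaller graphs by padding them with isolated vertices.

\begin{theorem}[{Expander Routing, \cite[Theorem 1.1 and Corollary 1.2]{CHS24}}]\label{thm:CHS}
In a simple graph with $s$ vertices and conductance at least $\phi$, let each vertex $v$ be the source and the destination of at most $\deg(v)$ tokens, addressed by identifier. The tokens can be moved to their destinations deterministically in $\poly(1/\phi)\,2^{O(\sqrt{\log s\log\log s})}$ rounds. For constant $\gamma>0$, they can be moved deterministically in $\poly(1/\phi)\log^{O(1/\gamma)}s$ rounds, after $s^{O(\gamma)}+\poly(1/\phi)\log^{O(1/\gamma)}s$ rounds of preprocessing.
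\end{theorem}

Tokens that move for $t$ rounds trace walks of quality $O(t)$. Suppose that $s\le N$ and $\phi=\lambda^{-O(1)}$. We use the first bound if $\gamma=\gamma^*$ and the second if $\gamma$ is constant. In both cases the total time is $n^{O(\gamma)}$ and the walks have quality $\lambda^{O(1/\gamma)}$.

\begin{theorem}[{Separated Decomposition, \cite[Corollary 1.8]{REGH22}}]\label{thm:REGH}
For any $R\ge 1$, a deterministic algorithm with $\tO(R)$ rounds computes $O(\log n)$ families of vertex sets that together cover $V(G)$. Each set induces a subgraph of diameter $\tO(R)$, and distinct sets of one family are at distance at least $R$.
\end{theorem}

The last tool is a standard property of expanders.

\begin{lemma}\label{lem:expflow}
Take a simple graph with at most $N$ vertices and conductance at least $\phi$. Let weighted vertex pairs be given, with total weight at most $w$ at each vertex. Then the pairs have a fractional routing of dilation $O(\phi^{-2}\log N)$ and weighted congestion $O(w\phi^{-2}\log N)$.
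\end{lemma}
\begin{proof}
Let $\pi$ be the stationary distribution. After $t=O(\phi^{-2}\log N)$ moves, a lazy random walk from any vertex is at each vertex $x$ with probability at least $\pi(x)/2$ \cite{JS89}. For each pair, draw $x$ from $\pi$ and join two lazy walks, one from each end, conditioned to finish at $x$. Each trajectory is then at most twice as likely as for an unconditioned walk. The unconditioned walks start with mass at most $w\deg(v)$ at each vertex $v$. A move preserves this bound and sends mass at most $w$ over each edge.
\end{proof}

\section{Packing Short Walks}\label{sec:packing}

This section solves the two-color problem. We either find many short walks from red to blue, or we find prices of small total value under which every such walk is expensive. We allow slightly more general families of walks, because Section~\ref{sec:scaling} needs them.

\subsection{Intuition and Proof Sketch}

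The price of an arc grows exponentially with its load, as in \cite{AAP93}, and we accept cheap walks until none is left. To accept many walks at once, we count the cheap walks through each arc. These counts form a flow in a layered graph. We halve this flow repeatedly until it becomes a set of almost disjoint walks.

Path counting and rounding along trails are used in a similar way in \cite{Coh95,HHS23}. We include a full proof because we need the local bound on prices in item 3 below.

\subsection{General Result}

\begin{theorem}[Packing]\label{thm:packing}
Let $H$ be a graph, $k\ge1$ an integer, $S$ a set of vertices, and $E_{\rm mid},E_{\rm end}$ two sets of arcs. A \emph{candidate} is a walk of between $1$ and $k$ arcs that starts in $S$, has its last arc in $E_{\rm end}$, and has all its other arcs in $E_{\rm mid}$.

In $\poly(k,\log N)$ rounds on $H$, one can deterministically compute a multiset $\cP$ of candidates and a price $p(e)\in\{0,\dots,2k\}$ for each arc $e$, such that:
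\begin{enumerate}
\item Each arc lies on at most $\Lambda$ walks of $\cP$.
\item The prices along any candidate sum to at least $k$.
\item For every set $Y$ of arcs, $\sum_{e\in Y}p(e)$ is at most $3k$ times the number of walks of $\cP$ that contain an arc of $Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
Start with $\cP=\emptyset$. Let $\load(e)$ be the number of walks of $\cP$ that contain $e$, and let $p(e)=2^{\load(e)}-1$. A candidate is \emph{cheap} if its prices, counted with multiplicity, sum to less than $k$. The algorithm repeatedly adds a set of arc-disjoint cheap candidates to $\cP$.

An arc on a cheap candidate has $2^{\load(e)}\le k$, and hence $\load(e)\le\Lambda-1$. This gives item 1 and the bound $p(e)\le2k$.

For item 3, charge each arc of positive price to the last added walk that contains it. If the arc had price $p'(e)$ just before that walk was added, its final price is $2p'(e)+1$. The walk was cheap, so the arcs charged to it have total final price at most $2k+k$.

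To obtain item 2 we must eliminate all cheap candidates. Let $c(e)$ be the number of pairs consisting of a cheap candidate and a position at which it uses $e$. These numbers never increase. Initially $c(e)\le k^2(2N)^k\le2^r$ for an integer $r=O(k\log N)$.

We run one phase for each $\Delta=2^r,2^{r-1},\dots,1$. At the start of a phase, $c(e)\le\Delta$ for all $e$. Call $e$ \emph{heavy} if $c(e)>\Delta/2$. When there are $h$ heavy arcs, Claim~\ref{cl:batch} below finds at least $h/(16k^4)$ arc-disjoint cheap candidates that each contain a heavy arc. We add them to $\cP$ and repeat.

The potential $\Psi=\sum_{e\text{ heavy}}(\Lambda-\load(e))$ satisfies $h\le\Psi\le\Lambda h$. Each repetition lowers it by at least $h/(16k^4)\ge\Psi/(16k^4\Lambda)$. Thus no heavy arc remains after $O(k^4\Lambda\log N)$ repetitions, and the phase ends. After the phase $\Delta=1$ we have $c(e)=0$ for all $e$, so no candidate is cheap.
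\end{proof}

The proof of Claim~\ref{cl:batch} uses a rounding step. A \emph{layered graph} is a directed graph with layers $0,\dots,k$ in which every arc goes from one layer to the next. The vertices of layer $0$ are its sources. Some other vertices, which have no outgoing arcs, are designated as sinks, and the remaining vertices are internal. A flow $g$ is nonnegative and is conserved at internal vertices. Its value $|g|$ is the total flow leaving the sources.

\begin{claim}\label{cl:halve}
Let $g$ be an integral flow with values at most $2^r$ in a layered graph. In $\poly(k,r,\log N)$ rounds on that graph, one can compute an integral flow $g'\le\lceil g/2\rceil$ with $|g'|\ge(1-\frac1{2r})\,|g|/2$.
\end{claim}
\begin{proof}
Call an arc \emph{odd} if its flow is odd. There are at most $\sum_ag(a)\le k|g|$ odd arcs. Each internal vertex meets an even number of them, and it pairs them up arbitrarily. If we ignore directions, the pairs chain the odd arcs into closed trails and trails that end at sources or sinks.

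Let $s=8kr$. On each trail with more than $s$ arcs, compute a maximal set of arcs that are pairwise more than $s$ positions apart. This is a maximal independent set in a graph of degree at most $2s$. Cut the trail at the head of each selected arc. All resulting pieces, including the uncut trails, have $O(s)$ arcs. A trail with $\ell>s$ arcs is cut at most $2\ell/s$ times, so there are at most $|g|/(4r)$ cuts in total.

Push one unit along each piece, adding $1$ on the arcs traversed forwards and subtracting $1$ on the arcs traversed backwards. The two directions of a piece have opposite effects, so the piece can choose a direction that does not decrease the flow leaving the sources. All values are now even and nonnegative, and we divide them by two. The result is at most $\lceil g/2\rceil$, and at least $|g|/2$ leaves the sources. Conservation fails only at cuts, by at most one unit per cut.

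We restore conservation in two passes. First, going from the last layer to the first, each internal vertex with more inflow than outflow lowers its incoming values until the two agree. Lowering an arc by one removes a unit of surplus at its head. It also either adds at most one unit of surplus at its tail or lowers the flow leaving the sources by one. The sources therefore lose at most $|g|/(4r)$ in total, and afterwards no internal vertex has a surplus.

Second, going from the first layer to the last, each internal vertex lowers its outgoing values to match its inflow. This does not change the arcs leaving the sources. We obtain a flow of value at least $|g|/2-|g|/(4r)$.
\end{proof}

\begin{claim}\label{cl:batch}
Suppose that $c(e)\le\Delta$ for all arcs and that $h$ arcs are heavy. In $\poly(k,\log N)$ rounds, one can find at least $h/(16k^4)$ arc-disjoint cheap candidates that each contain a heavy arc.
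\end{claim}
\begin{proof}
Let $\cW$ be the set of cheap candidates that contain a heavy arc. A candidate has at most $k$ positions, so $|\cW|\ge h\Delta/(2k)$.

We build a layered graph whose source--sink paths correspond bijectively to $\cW$. A state $(v,i,s,\beta)$ in layer $i<k$ records the current vertex $v$, the price $s<k$ paid so far, and a bit $\beta$ telling whether a heavy arc has been used. Layer $0$ consists of the states $(v,0,0,0)$ with $v\in S$. Each layer $i\ge1$ also contains a sink $(v,i)$ for each vertex $v$.

Consider an arc $e$ from $u$ to $v$ and a state $(u,i,s,\beta)$ with $s+p(e)<k$. Let $\beta'=1$ if $\beta=1$ or $e$ is heavy, and let $\beta'=0$ otherwise.
\begin{itemize}
\item If $e\in E_{\rm mid}$ and $i+1<k$, add an arc from the state to $(v,i+1,s+p(e),\beta')$.
\item If $e\in E_{\rm end}$ and $\beta'=1$, add an arc from the state to the sink $(v,i+1)$.
\end{itemize}
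Each arc of $H$ gives rise to at most $4k^2$ arcs, so $H$ simulates the layered graph with slowdown $O(k^2)$.

Let $g(a)$ be the number of source--sink paths through the arc $a$. One forward pass and one backward pass compute $g$, using numbers of $O(r)$ bits. The same computation without the bit $\beta$ gives the numbers $c(e)$, and we run it first to identify the heavy arcs.

The function $g$ is an integral flow with $g\le\Delta$ and $|g|=|\cW|$. Apply Claim~\ref{cl:halve} $\log_2\Delta\le r$ times. Since $(1-\frac1{2r})^r\ge\frac12$, we get a flow with values in $\{0,1\}$ whose value is at least $|\cW|/(2\Delta)\ge h/(4k)$.

Match incoming to outgoing flow arcs at each state. This splits the flow into at least $h/(4k)$ walks of $\cW$, with at most $4k^2$ of them through any arc of $H$. Each of these walks shares an arc with fewer than $4k^3$ others. A maximal independent set of their conflict graph has size at least $h/(16k^4)$.
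\end{proof}

\section{Separating Terminals Bit by Bit}\label{sec:separation}

We now cluster a set of terminals so that routing inside a cluster is easy, while a small increase in edge lengths puts different clusters far apart. Such increases in length are known as moving cuts \cite{HWZ21,HRG22}.

\subsection{Intuition and Proof Sketch}

We maintain a virtual graph on the terminals and take its expander decomposition as the current clustering. Any two cluster identifiers differ in some bit. Hence $O(\log n)$ red--blue instances of Theorem~\ref{thm:packing} account for all short paths between different clusters.

If all of these packings are small, the sum of their prices separates the clusters. Otherwise one packing contains a large matching between different clusters, and we add it to the virtual graph. A random walk along the earlier matchings mostly stays in its own cluster, so the new matching increases its entropy. Entropy is bounded, and so this happens only polylogarithmically many times. The entropy potential is due to Khandekar, Khot, Orecchia and Vishnoi \cite{KKOV07}.

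\subsection{Main Proof}

\begin{theorem}[Terminal Separation]\label{thm:separation}
Let $H$ be a graph with a set $A$ of terminals, let $K\ge1$ be an integer, and let $\alpha\in(0,1)$ satisfy $1/\alpha=\log^{O(1)}N$. In $\poly(K)\cdot n^{O(\gamma)}$ steps on $H$, one can deterministically compute a simple graph $X$ on $A$ and a nonnegative integer cost $z(e)$ for each edge of $H$. The components of $X$ are called \emph{clusters}, and the following hold.
\begin{enumerate}
\item Expansion Property: Each cluster is a single terminal or has conductance at least $\lambda^{-O(1)}$ in $X$.
\item Embedding Property: The edges of $X$ are realized by paths in $H$ with dilation at most $K$ and congestion $\log^{O(1)}N$.
\item Separation Property: Under the edge lengths $1+z(e)$, terminals of different clusters are at distance at least $K$.
\item Cost Property: $\sum_ez(e)\le\alpha K|A|$.
\end{enumerate}
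\end{theorem}

\begin{proof}
We may assume that $A\neq\emptyset$. Let $b=O(\log N)$ be the length of an identifier, and set
\[
\delta=\frac{\alpha}{6b\Lambda},\qquad \tau=\Big\lfloor\frac{5\ln N}{\delta}\Big\rfloor+1,\qquad\eta=\frac{\delta}{10\tau^2}.
\]
Iteration $t=1,\dots,\tau$ starts with matchings $M_1,\dots,M_{t-1}$ on $A$ and proceeds as follows.
\begin{enumerate}
\item Apply Theorem~\ref{thm:CS} with parameter $\eta$ to the simple graph on $A$ formed by these matchings. Let $X_t$ be the graph that remains. Each of its components has diameter $\lambda^{O(1)}$, and it finds its smallest identifier by flooding. This is the identifier of the component.
\item For each $i\le b$, color a terminal red if bit $i$ of its component's identifier is $0$, and blue otherwise. Apply Theorem~\ref{thm:packing} with length bound $K$, where $S$ is the set of red terminals, $E_{\rm mid}$ contains all arcs, and $E_{\rm end}$ contains the arcs that enter blue terminals. Call the output $\cP_i,p_i$.
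\item If $|\cP_i|\le\alpha|A|/(3b)$ for all $i$, stop. Output $X=X_t$, and let $z(e)$ be the sum of the prices $p_i$ over all $i$ and over both arcs of $e$.
\item Otherwise, take the first $i$ with $|\cP_i|>\alpha|A|/(3b)$. View each walk of $\cP_i$ as an edge between its two ends, and let $M_t$ be a maximal matching of these edges.
\end{enumerate}

A terminal is an end of at most $\Lambda$ walks of $\cP_i$, because all such walks use the same pendant arc. Therefore $|M_t|\ge|\cP_i|/(2\Lambda)\ge\delta|A|$. Every edge of $M_t$ joins two different components of $X_t$. Claim~\ref{cl:entropy} below deduces that the algorithm stops.

The expansion property follows from Theorem~\ref{thm:CS}, because $1/\eta$ is polylogarithmic. We realize each matching edge by its walk with loops erased. The congestion is then at most $2\Lambda\tau$, which gives the embedding property. It also shows that one round on the virtual graph takes $\poly(K,\log N)$ rounds on $H$, and the bound on the number of steps follows.

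For the separation property, take a path between terminals of different clusters. For some bit $i$, one of its ends is red and the other is blue. If the path has more than $K$ edges, there is nothing to prove. Otherwise, traversed from its red end, it is a candidate for bit $i$, and so its total cost is at least $K$.

Finally, item 3 of Theorem~\ref{thm:packing} gives $\sum_ez(e)\le3K\sum_i|\cP_i|\le\alpha K|A|$.
\end{proof}

\begin{claim}\label{cl:entropy}
Fewer than $\tau$ matchings are created.
\end{claim}
\begin{proof}
For the analysis, give each terminal $a$ a probability distribution $\pi_a$ on $A$, initially concentrated on $a$. Whenever a matching is created, replace $\pi_a$ and $\pi_{a'}$ by their average for each of its edges $\{a,a'\}$. The sum of the entropies, measured in nats, lies between $0$ and $|A|\ln N$.

Averaging two distributions raises the sum of their entropies by the sum of their Kullback--Leibler divergences from the average. If the two have total variation distance $\theta$, each is at distance $\theta/2$ from the average. By Pinsker's inequality, the gain is then at least $\theta^2$.

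Fix an iteration $t$ that creates a matching. Define the \emph{leak} of $a$ as the mass of $\pi_a$ outside the component of $a$ in $X_t$. We follow the sum of the leaks, for this fixed $X_t$, through the matchings $M_1,\dots,M_{t-1}$. It starts at zero. Averaging within a component preserves it, and averaging across two components raises it by at most one.

The decomposition in iteration $t$ removed at most $\eta\tau|A|$ edges, and each of them occurs in at most $\tau$ matchings. So just before $M_t$ is applied, the leaks sum to at most $\eta\tau^2|A|=\delta|A|/10$.

Consequently, at most $\delta|A|/5$ edges of $M_t$ have two leaks that sum to more than $1/2$. At least $4\delta|A|/5$ edges of $M_t$ remain. The ends of such an edge lie in different components, so their distributions have total variation distance at least $1/2$. Thus $M_t$ raises the total entropy by at least $\delta|A|/5$. This can happen at most $5\ln N/\delta<\tau$ times.
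\end{proof}

\section{A General Scaling Result}\label{sec:scaling}

The construction in this section depends only on the graph. Its guarantee holds for all sets of requests at once.

\subsection{Intuition and Proof Sketch}

Consider a flow in $H$ of congestion $k$ whose paths have length about $k$. We want to reroute it in a new graph with few hops and small congestion. We attach enough terminals that each is responsible for one unit of flow, and we cluster them by Theorem~\ref{thm:separation}. A flow path with both ends in one cluster can use the expander of that cluster.

Any other flow path must escape from a ball around its cluster. Escaping within $k$ hops means crossing edges of large total cost $z$, so a packing of escape walks is small. We place new terminals on the arcs according to the prices of this packing. This produces at most half as many terminals as before, and every escaping path meets enough of them to spread its flow evenly.

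Each new terminal lies on a packed walk that leads back to the cluster. A flow path can therefore reach the new terminal through the expander and one more edge. We do this at both ends of the path and continue with its middle part and the new terminals. There are $O(\log n)$ levels, and their losses add up rather than multiply. The additional edges play the role that boundary-linkedness plays in the expander hierarchies of \cite{GRST21,HHLRS24}.

\subsection{Main Proof}

\begin{theorem}[Scaling]\label{thm:scaling}
There is an integer $L=\lambda^{O(1)}$, with $L\ge8$, for which the following holds. Given a graph $H$ and an integer $k\ge4$, one can deterministically compute in $\poly(k)\cdot n^{O(\gamma)}$ steps a graph $H'$ on $V(H)$ such that:
\begin{enumerate}
\item The edges of $H'$ are realized by paths in $H$ with dilation at most $4k$ and congestion at most $kL$.
\item Let $q\ge k$. Every set of requests that has a fractional routing of quality at most $q$ in $H$ has a fractional routing of quality at most $Lq/k$ in $H'$.
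\end{enumerate}
\end{theorem}

\paragraph{The Algorithm}
Let $A_0$ consist of $k\deg_H(v)$ terminals at each vertex $v$. Given $A_i$, let $H_i$ be the graph $kH$ with the terminals of $A_i$ attached. One round on $H_i$ takes $k$ rounds on $H$. As long as $A_i$ is nonempty, we do the following.

\begin{enumerate}
\item \emph{Clusters.} Apply Theorem~\ref{thm:separation} to $H_i$ and $A_i$ with $K=4k$ and $\alpha=1/(80\Lambda)$. Call the output $X_i,z_i$.

\item \emph{Regions.} The region $U_C$ of a cluster $C$ is the set of vertices of $H_i$ at distance less than $2k$ from $C$ under the lengths $1+z_i$. By the separation property, the regions are disjoint. They are found by $2k$ rounds of Bellman--Ford.

\item \emph{Escape walks.} Apply Theorem~\ref{thm:packing} to $H_i$ with length bound $k$ and $S=A_i$. Let $E_{\rm mid}$ contain the arcs that have both ends in one region and whose head is not a terminal. Let $E_{\rm end}$ contain the arcs whose tail lies in a region and whose head lies outside that region. Call the output $\cP,p$.

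\item \emph{New terminals.} For each arc $e$ of $H$, let $\bar p(e)$ be the smallest price among its $k$ copies, and create $\bar p(e)$ terminals \emph{on} $e$. Also create one terminal on each pendant arc of positive price. A terminal on an arc with tail $v$ is attached to $\base(v)$. These terminals form $A_{i+1}$.

\item \emph{Links.} Using Claim~\ref{cl:assign}, assign each $x\in A_{i+1}$ to a walk of $\cP$ that contains the arc of $x$ or a copy of it. Create a \emph{link} between $x$ and the terminal of $A_i$ at which this walk starts. The link is realized by the prefix of the walk that ends at the tail of that arc.
\end{enumerate}

For each edge of each $X_i$, and for each link, the graph $H'$ has a separate edge between the bases of the two terminals. We realize it in $H$ by dropping pendant edges, forgetting which copies were used, and erasing loops. If the two bases coincide, we omit the edge.

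We will use two properties of the candidates in step 3.
\begin{itemize}
\item[(a)] If a candidate starts in the cluster $C$, then the tails of all its arcs lie in $U_C$ and its last vertex does not.
\item[(b)] Only the first and the last arc of a candidate can be pendant.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:scaling}]
We use Claims~\ref{cl:assign}--\ref{cl:short}, which are proved below. By Claim~\ref{cl:shrink} there are $O(\log N)$ levels, which gives the bound on the number of steps.

On each level, an edge of $kH$ is used by polylogarithmically many edges of $X_i$. It also lies on at most $2\Lambda$ walks of $\cP$, and each of those carries $O(\log N)$ links by Claim~\ref{cl:assign}. Summing over the $k$ copies and over the levels gives congestion $k\log^{O(1)}N$. All realizing paths have length at most $4k$. This proves item 1.

For item 2, take a fractional routing of quality at most $q$ that is supported on paths. Cut each path into at most $\lceil q/(k-2)\rceil\le3q/k$ pieces, each with between $1$ and $k-2$ edges. Give each piece the probability of its path, multiplied by $k/q$, as its weight. Each edge then carries weight at most $k$.

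Replace the pieces as in Claim~\ref{cl:short}, concatenate the replacements, and undo the scaling of the weights. The result is a fractional routing in $H'$ whose dilation and congestion are both at most $\lambda^{O(1)}q/k$.
\end{proof}

\begin{claim}\label{cl:assign}
We have $|A_{i+1}|\le5|\cP|$. The assignment in step 5 can be computed in $\poly(k,\log N)$ rounds so that each walk receives $O(\log N)$ terminals.
\end{claim}
\begin{proof}
By item 3 of Theorem~\ref{thm:packing}, a pendant arc of positive price lies on a walk of $\cP$. Assign its terminal to any such walk. By (b), each walk receives at most two of these terminals.

Now let $B$ be any set of new terminals on arcs of $H$. Let $Y$ contain all copies of their arcs, and let $\Gamma(B)$ consist of the walks of $\cP$ that meet $Y$. Item 3 of Theorem~\ref{thm:packing} gives
\begin{equation}\label{eq:hall}
k|B|\le\sum_{e\in Y}p(e)\le3k|\Gamma(B)|.
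\end{equation}
Taking all such terminals for $B$ shows that $|A_{i+1}|\le3|\cP|+2|\cP|$.

To assign them, repeatedly compute a maximal matching $M$ between the unassigned terminals and all walks of $\cP$. Here a terminal is adjacent to each walk that contains a copy of its arc. This bipartite graph has degree $\poly(k,\log N)$, because prices are at most $2k$ and loads are at most $\Lambda$.

Let $B'$ be the set of terminals that remain unassigned. By maximality, every walk of $\Gamma(B')$ is matched, so \eqref{eq:hall} gives $|B'|\le3|M|$. Each repetition thus assigns at least a quarter of the remaining terminals, and it gives at most one terminal to each walk. Hence $O(\log N)$ repetitions suffice.
\end{proof}

\begin{claim}\label{cl:shrink}
We have $|A_{i+1}|\le|A_i|/2$.
\end{claim}
\begin{proof}
By (a), each walk of $\cP$ contains a path from a cluster $C$ to a vertex outside $U_C$. This path has at most $k$ edges, and its length under $1+z_i$ is at least $2k$. Its edges therefore have total cost at least $k$. An edge lies on at most $2\Lambda$ walks of $\cP$, so the cost property gives
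\[
k|\cP|\le2\Lambda\sum_ez_i(e)\le2\Lambda\cdot\alpha\cdot4k|A_i|=k|A_i|/10.
\]
Now apply Claim~\ref{cl:assign}.
\end{proof}

\begin{claim}\label{cl:short}
Let weighted paths in $H$ be given, each with between $1$ and $k-2$ edges, such that each edge carries total weight at most $k$. Each path can be replaced by a random walk in $H'$ with the same endpoints, so that the dilation and the weighted congestion are at most $\lambda^{O(1)}$.
\end{claim}
\begin{proof}
We run a random process for each path $P$. The randomness is used only in this proof. A \emph{state} on level $i$ is a triple $(a,P',a')$, where $a$ and $a'$ are distinct terminals of $A_i$ and $P'$ is a subpath of $P$ from $\base(a)$ to $\base(a')$. The subpath may be a single vertex.

The \emph{usage} of a terminal is the sum, over all paths, of the weight of the path times the probability that the terminal occurs in its state. We maintain the invariant that every terminal has usage at most one.

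On level $0$, take $P'=P$ and choose $a$ and $a'$ uniformly among the terminals at its two endpoints. The paths that end at $v$ have total weight at most $k\deg_H(v)$, so the invariant holds.

\emph{One level.} Let $(a,P',a')$ be the state on level $i$, and let $C$ and $C'$ be the clusters of $a$ and $a'$. If $C=C'$, record the pair $(a,a')$ for routing in $X_i$ and stop.

Otherwise, extend $P'$ by the two pendant edges to a path $\widehat P$ from $a$ to $a'$. It has at most $k$ edges, and $a'\notin U_C$. Consider the shortest prefix of $\widehat P$ that ends outside $U_C$. For every choice of copies of its edges, this prefix is a candidate in step 3. We choose a terminal $x\in A_{i+1}$ on one of its arcs.
\begin{itemize}
\item If the prefix contains a pendant arc of positive price, let $x$ be the terminal on such an arc.
\item Otherwise, choose the cheapest copy of each arc. Item 2 of Theorem~\ref{thm:packing} shows that the values $\bar p(e)$ along the prefix sum to at least $k$. So at least $k$ new terminals lie on its arcs, and we choose $x$ uniformly among them.
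\end{itemize}
Choose $x'$ in the same way, using the reverse of $\widehat P$ and the region $U_{C'}$.

The tail of the arc of $x$ lies in an initial segment of $\widehat P$ that is contained in $U_C$. The tail of the arc of $x'$ lies in a final segment that is contained in $U_{C'}$. The regions are disjoint, so the first tail strictly precedes the second. Hence $x\ne x'$, and these two terminals, together with the subpath between their bases, form a state on level $i+1$.

The walk to which $x$ is assigned contains an arc with tail in $U_C$. By (a) and the disjointness of the regions, it starts at a terminal $u\in C$. In the same way, $x'$ is linked to a terminal $u'\in C'$. Record the pairs $(a,u)$ and $(a',u')$ for routing in $X_i$.

The replacement of $P'$ goes from $a$ to $u$ in $X_i$ and takes the link to $x$. It then follows the replacement for the next state to $x'$, takes the link to $u'$, and goes to $a'$ in $X_i$. The process stops within $O(\log N)$ levels, because the sets $A_i$ become empty.

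\emph{The invariant.} Consider a new terminal on an arc of $H$. Only paths through the underlying edge can choose it, and they have total weight at most $k$. Such a path traverses the edge once, so the arc belongs to at most one of its two prefixes. The path therefore chooses the terminal with probability at most $1/k$, and the usage is at most one.

Now consider a new terminal on a pendant arc of $a\in A_i$. It is chosen only from states that contain $a$, and at most once from each. Its usage is at most that of $a$.

\emph{Congestion and dilation.} By the invariant, each link carries weight at most one. At most $\Lambda$ walks of $\cP$ start at a given terminal of $A_i$, so $O(\Lambda\log N)$ terminals of $A_{i+1}$ are linked to it. The pairs recorded on level $i$ therefore have total weight $O(\log^2N)$ at each terminal.

Each recorded pair lies within one cluster. By the expansion property and Lemma~\ref{lem:expflow}, the pairs can be routed in $X_i$ with dilation and congestion $\lambda^{O(1)}$. Different levels use different edges of $H'$. A replacement uses at most two such routes and two links per level, so its length is $\lambda^{O(1)}$ as well.
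\end{proof}

\section{Routing in $\OPT\cdot n^{o(1)}$ \congest{} Rounds}\label{sec:routing}

We first deduce Theorem~\ref{thm:routing} from a statement about networks of small diameter, in which global sums are cheap. We prove that statement in Section~\ref{sec:onepass} and turn to the applications in Section~\ref{sec:cor}.

\begin{lemma}\label{lem:onepass}
Let $1\le Q\le\poly(n)$, and let $\alpha\in(0,1)$ satisfy $1/\alpha=\log^{O(1)}n$. Let $G_0$ be a subgraph of the network with diameter $\tO(Q)$, and let $A$ be a set of request ends at its nodes. There is a deterministic algorithm on $G_0$, with $Q\cdot n^{O(\gamma)}$ rounds, that connects some of the requests by walks of quality $Q\cdot\lambda^{O(1/\gamma)}$.

If a set $\cR$ of requests has all its ends in $A$ and has a routing of quality at most $Q$ in $G_0$, then all but at most $2\alpha|A|$ requests of $\cR$ are connected.
\end{lemma}

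The algorithm does not know $\cR$, and $A$ may contain ends whose partners lie outside $G_0$.

\subsection{Proof of Theorem~\ref{thm:routing}}

\begin{proof}
We try the guesses $Q=1,2,4,\dots$ in turn, up to the polynomial bound on $\OPT$. For each guess, apply Theorem~\ref{thm:REGH} with $R=2Q+1$ to obtain $\chi=O(\log n)$ families. Enlarge each set by adding all nodes within distance $Q$ of it. The enlarged sets of one family are disjoint, and each of them induces a subgraph of diameter $\tO(Q)$.

We then perform $O(\log n)$ \emph{passes}. A pass goes through the families one at a time. For each family it runs Lemma~\ref{lem:onepass} in all enlarged sets in parallel, with $\alpha=1/(8\chi)$. In an enlarged set, $A$ contains the local ends of all requests that were unconnected at the start of the pass. A request that is connected several times keeps its first connection.

Each subroutine is given a number of rounds that depends only on $n$ and $Q$, so the nodes stay synchronized. One guess takes $Q\cdot n^{O(\gamma)}$ rounds.

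Suppose that $Q\ge\OPT$, and fix an optimal routing. Each of its paths starts in some set of the decomposition and stays inside the enlargement of that set. Assign the request to that enlarged set.

Let $m$ requests be unconnected at the start of a pass. The sizes $|A|$ in this pass sum to at most $2\chi m$. In each enlarged set, apply Lemma~\ref{lem:onepass} to the unconnected requests assigned to it. It follows that at most $2\alpha\cdot2\chi m=m/2$ requests remain unconnected. Hence the passes for this guess connect all requests.

The first guess with $Q\ge\OPT$ is less than $2\,\OPT$. Summing over guesses, passes and families, all requests are connected by round $\OPT\cdot n^{O(\gamma)}$, and the walks have quality $\OPT\cdot\lambda^{O(1/\gamma)}$. The choice $\gamma=\gamma^*$ gives the first statement of the theorem. Choosing $\gamma$ to be a small constant multiple of $\eps$ gives the second, since $\lambda^{O(1/\gamma)}=\log^{O(1/\gamma^2)}n$.
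\end{proof}

\subsection{Proof of Lemma~\ref{lem:onepass}}\label{sec:onepass}

\begin{proof}
\emph{Scaling.} Let $J=\lceil1/\gamma\rceil$ and $k=\max\{4,\lceil Q^{1/J}\rceil\}$. Then $Q\le k^J\le4^JQ$ and $k\le n^{O(\gamma)}$. For $j=0,\dots,J-1$, obtain $G_{j+1}$ by applying Theorem~\ref{thm:scaling} to $G_j$ with parameter $k$.

Write $B=kL$. By Claim~\ref{cl:pipeline} below and by \eqref{eq:params}, one round on any $G_j$ takes at most
\[
B^{J+1}\le B\,(4L)^JQ\le Q\cdot n^{O(\gamma)}
\]
rounds on $G_0$. A global sum takes $\tO(Q)$ rounds on a breadth-first search tree of $G_0$. So one step takes $Q\cdot n^{O(\gamma)}$ rounds, and it suffices to use $n^{O(\gamma)}$ steps. The construction of $G_1,\dots,G_J$ meets this bound.

By induction on $j$, the set $\cR$ has a fractional routing of quality at most $L^jk^{J-j}$ in $G_j$. For $j<J$ this bound is at least $k$, as Theorem~\ref{thm:scaling} requires. In $G_J$ the quality is thus at most $q:=L^J=\lambda^{O(1/\gamma)}$.

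\emph{Clustering the ends.} Let $H$ be the graph $qG_J$ with one terminal attached for each end in $A$. Spreading the flow evenly over the copies gives a fractional routing of $\cR$ between the terminals of $H$. It has congestion at most $1$ and dilation at most $q+2\le2q$.

Apply Theorem~\ref{thm:separation} to $H$ with $K=4q$ and the given $\alpha$, obtaining $X$ and $z$. By \eqref{eq:params}, this takes $n^{O(\gamma)}$ steps. Suppose that the ends of a request of $\cR$ lie in different clusters. By the separation property, each of its walks then has total cost at least $4q-2q=2q$. Since the congestion is at most $1$, the number of such requests is at most
\[
\frac{1}{2q}\sum_ez(e)\le\frac{4\alpha q|A|}{2q}=2\alpha|A|.
\]

\emph{Meeting inside a cluster.} It remains to connect every request whose ends lie in one cluster. Each cluster numbers its terminals $1,\dots,s$ along a breadth-first search tree in $X$. Each terminal creates a token that carries its label.

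We sort the tokens by label with Batcher's sorting network \cite{Bat68}, which has $O(\log^2N)$ layers of disjoint comparators. This reduction from sorting to routing also appears in \cite{CHS24}. A layer takes two calls to Theorem~\ref{thm:CHS}. The first brings the two tokens of each comparator together, and the second sends one of them back. After the last layer, each terminal $i<s$ sends a copy of its token to terminal $i+1$.

Tokens with equal labels are adjacent in the sorted order, so they have now met. By retracing their moves we inform both ends and obtain a schedule between them. All of this takes $n^{O(\gamma)}$ rounds on $X$, and hence $n^{O(\gamma)}$ steps on $G_J$.

The resulting walks have quality $\lambda^{O(1/\gamma)}$ in $X$. Mapping them to $G_J$ multiplies the quality by at most $q\log^{O(1)}N$. Mapping them from $G_J$ to $G_0$ multiplies it by at most $B^J\le(4L)^JQ$. Their final quality is $Q\cdot\lambda^{O(1/\gamma)}$.

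\emph{The choice of $N$.} Each edge of $G_{j+1}$ uses at least one edge of $G_j$, so $|E(G_j)|\le n^2B^j\le n^2(4L)^JQ$. Taking copies and attaching terminals multiplies the size by $O(k+q)$ and adds at most $O(|A|)$. By \eqref{eq:params}, we have $(4L)^J=n^{o(1)}$ whichever polynomial is chosen for $N$. Also, $k\le4Q$. A sufficiently large fixed polynomial therefore bounds all sizes and length parameters.
\end{proof}

\begin{claim}[Pipelining]\label{cl:pipeline}
For each $j\le J$ there is a deterministic protocol on $G_0$ with the following behavior. At every time divisible by $B^j$, each arc of $G_j$ accepts one message, and the message is delivered exactly $B^{j+1}$ rounds later.
\end{claim}
\begin{proof}
For $j=0$, send the message directly and hold it at the receiver until its delivery time.

Assume the claim for $j$. Each edge of $G_j$ lies on at most $B$ of the paths that realize edges of $G_{j+1}$. Its endpoints give these paths distinct numbers from $\{0,\dots,B-1\}$, in the order of their identifiers. Divide time into \emph{frames} of $B^{j+1}$ rounds. In every frame, the path with number $\sigma$ may hand one message to each arc of this edge at offset $\sigma B^j$.

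A message that is waiting at the start of a frame is handed over during that frame. It reaches the next vertex of its path before the following frame ends. We let every message advance by exactly one edge every two frames.

Messages that enter one path in different frames, in the same direction, then use each of its arcs in different frames. Messages on different paths use different offsets. So no two messages conflict.

A path has at most $4k$ edges, so a message arrives within $8k\le B$ frames. We hold it until exactly $B$ frames, that is, $B^{j+2}$ rounds, have passed. The timing identifies the path to which a message belongs, so messages need no additional header.
\end{proof}

\subsection{Corollaries}\label{sec:cor}

To pass from routing to aggregation, we need to know that requests along a forest have small $\OPT$. A similar passage between pairs and parts is used in \cite{HWZ21}.

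\begin{lemma}\label{lem:forest}
If a set of requests has a routing of congestion at most $2$ in a forest $F\subseteq G$, then its optimum in $G$ is $O(\SQ(G)\log n)$.
\end{lemma}
\begin{proof}
We may assume that the routing consists of paths. Take a heavy-light decomposition of $F$ \cite{ST83}. The heavy paths are vertex-disjoint, and each routing path splits into $O(\log n)$ light edges and $O(\log n)$ segments of heavy paths. We count only segments with at least one edge.

A vertex meets at most two heavy edges, so it lies on at most four segments. The segments are intervals on disjoint paths. They can therefore be split into four classes, each consisting of vertex-disjoint segments.

The vertex sets of one class have a shortcut of quality $\SQ(G)$. Use it to replace each segment by a path of length at most $\SQ(G)$. Each class contributes congestion at most $\SQ(G)+1$, and the light edges contribute at most $2$.
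\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shortcuts} and Corollary~\ref{cor:mst}]
After each guess in the algorithm of Theorem~\ref{thm:routing}, we check in $O(D)\le O(\SQ(G))$ rounds whether all requests are connected. In this way all nodes know when a call to that algorithm has finished.

\emph{Forests.} First suppose that the given subgraph is a forest $F$. We contract its Euler tours, as in parallel list ranking \cite{CV86}. Each node orders its neighbors in $F$ cyclically. The successor of an arc $(u,v)$ is $(v,w)$, where $w$ follows $u$ in the order at $v$. The arcs of each tree then form one cyclic list. An arc is hosted by its tail, and isolated nodes need no communication.

We shorten the lists in stages. In every list with at least two elements, each element forms a request with its current successor. The request is labeled by the identifier of the element. The tour segments between consecutive elements route these requests in $F$ with congestion at most $2$. By Lemma~\ref{lem:forest}, we can connect them using Theorem~\ref{thm:routing} with $\OPT=O(\SQ(G)\log n)$.

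By replaying the connections polylogarithmically many times, compute a maximal independent set of each such list. Each selected element records its successor as its \emph{parent}, introduces its two neighbors to each other, and leaves the list. This removes at least a third of the list, and never all of it.

After $O(\log n)$ stages, one element of each list remains. The parent pointers form a tree of depth $O(\log n)$ on the arcs of each component. Each node passes its value to one arc that it hosts. Replaying the stages forwards and then backwards computes a sum or a minimum in each component and announces it to the nodes of that component.

\emph{General subgraphs.} For an arbitrary $G'$, run Bor\r{u}vka's algorithm on its edges. Use the given weights, if any, and break ties by identifiers. In each of the $O(\log n)$ phases, apply the forest procedure to the current forest. Each tree first finds its smallest identifier, and nodes exchange this value with their neighbors. Each tree then finds and adds its lightest outgoing edge in $G'$.

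The result is a minimum spanning forest of $G'$, and we apply the forest procedure to it once more. With the first algorithm of Theorem~\ref{thm:routing}, everything takes $\SQ(G)\cdot\rho(n)$ rounds. This proves item 1 of Theorem~\ref{thm:shortcuts}. Taking $G'=G$ proves Corollary~\ref{cor:mst}.

For item 2, use the second algorithm of Theorem~\ref{thm:routing} with $\eps/2$. The shortcut subgraph of a component is the union of the walks that realize its parent pointers in the last run of the forest procedure. The walks of one stage have quality $\SQ(G)\log^{O(1/\eps^2)}n$. There are $O(\log n)$ stages, and any two nodes of a component are joined by $O(\log n)$ such walks. The shortcut therefore has quality $\SQ(G)\log^{O(1/\eps^2)}n$.
\end{proof}

\end{document}
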